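# Green measures of holomorphic endomorphisms of $\mathbb P^k$ have polynomial Fourier decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic endomorphism of $\mathbb P^k$ of degree $d\ge2$, and let $\mu$ be its measure of maximal entropy. We prove that, in any affine chart and away from the exceptional set of $f$, the Fourier transform of $\mu$ decays polynomially unless $\mu$ charges a real hyperplane. We assume no hyperbolicity, conformality, domination or nonlinearity. The same estimate holds for polynomial phases. In particular, the support of $\mu$ has positive Fourier dimension whenever it is not contained in a real algebraic hypersurface.

## 1. Introduction

### 1.1 Fourier dimension and Julia sets

A subset of $\mathbb R^N$ has *positive Fourier dimension* if it carries a probability measure with $|\hat\mu(\xi)|\le C(1+|\xi|)^{-\varepsilon}$ for some $\varepsilon>0$. This property fails for geometric reasons if the set lies in a hyperplane. It can also fail for arithmetic reasons, as it does for the triadic Cantor set. We show that for Green measures in complex dynamics, in every dimension, only the geometric obstruction occurs.

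Let $f:\mathbb P^k\to\mathbb P^k$ be holomorphic, of algebraic degree $d\ge2$. Its *Green measure* $\mu$ is its unique measure of maximal entropy, and $J=\operatorname{supp}\mu$ is its (small) *Julia set*. The *exceptional set* $\mathcal E$ is the largest totally invariant proper algebraic subset of $\mathbb P^k$. It has measure zero, it is empty for generic $f$, and it is disjoint from $J$ when $k=1$. We fix an arbitrary affine chart $\mathbb C^k=\mathbb R^{2k}$, which has full measure.

### 1.2 Earlier work and main results

Bourgain and Dyatlov [BD17] obtained polynomial decay on limit sets of Fuchsian groups from the sum-product phenomenon. Their method was extended to Kleinian Schottky groups [LNP21] and to nonlinear Cantor sets [SS24]. Leclerc [Le23] applied it to hyperbolic rational maps of $\mathbb P^1$. Nonlinear conformal iterated function systems in the plane are treated in [ARW24].

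Beyond the conformal setting, there are results for bunched attractors [Le23b], for certain product-like systems [BKS24], and for skew products [LR26]. Another line of work, beginning with Kaufman, obtains decay for nonlinear images of self-similar measures; see [MS18, BB25, BY26].

An endomorphism of $\mathbb P^k$ need not fit any of these settings. Critical points may lie in $J$, the Lyapunov exponents may be distinct without any dominated splitting, and the dynamics may be linear in some directions. To our knowledge, no general result was available for $k\ge2$. We prove the following.

**Theorem 1.1.** *Let $\Phi$ be a finite-dimensional normed space of real polynomials on $\mathbb R^{2k}$. Suppose that no nonzero element of $\Phi$ is constant on a set of positive $\mu$-measure. Let $\chi$ be a Hölder function on $\mathbb P^k$ whose support is disjoint from $\mathcal E$. Then there exist $C,\varepsilon>0$ such that*
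$$\Big|\int e^{i\varphi}\chi\,d\mu\Big|\le C(1+\|\varphi\|)^{-\varepsilon}\qquad\text{for all }\varphi\in\Phi .$$

For linear phases this gives a characterization.

**Theorem 1.2.** *If $J\cap\mathcal E=\emptyset$, the following are equivalent:*

1. *$\mu$ gives zero mass to every real affine hyperplane;*
2. *$\hat\mu(\xi)\to0$ as $|\xi|\to\infty$;*
3. *$\hat\mu$ decays polynomially.*

*For arbitrary $f$, conditions 1 and 2 are equivalent, and they imply that $J\cap\mathbb C^k$ has positive Fourier dimension.*

**Theorem 1.3.** *For every $f$, some nonempty relatively open subset of $J$ has positive Fourier dimension in its real affine span. If $J\cap\mathbb C^k$ is not contained in a real algebraic hypersurface, then Theorem 1.1 applies to every $\Phi$ containing no nonzero constant.*

The exponent $\varepsilon$ is not effective. When $J$ meets $\mathcal E$, we do not obtain a rate without the cutoff $\chi$.

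### 1.3 Strategy of the proof

We show that few frequencies have a large Fourier coefficient, and then that the dynamics spreads any given frequency over many others. This scheme is due to Baker, Khalil and Sahlsten [BKS24]. Both halves need new proofs here.

- Section 2 represents a piece of $\mu$ by a countable real-analytic iterated function system. We use the branch counting of Briend–Duval [BDu01] and Dinh–Sibony [DS10], and the nice sets of Rivera-Letelier [RL07]. A related inducing scheme appears in [SUZ14].
- Section 3 estimates composition operators. These estimates replace the distortion bounds of conformal dynamics.
- Section 4 reduces the problem to finite-dimensional spaces of phases.
- Section 5 proves a flattening theorem for cylinders of arbitrary shape. Earlier flattening theorems [RS20, Kh23] assume non-concentration on Euclidean balls. Our entropy argument is in the spirit of [Ho14, Va19].
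- Section 6 proves that the pulled-back phases do not concentrate. An invariance argument going back to Furstenberg [Fu63] shows that concentration would force the phase to be a function of linearizing coordinates. We exclude this using the mixing of $f$.

Constants $C,c>0$ may change from line to line.

## 2. A Bernoulli structure on the Julia set

### 2.1 The Green measure

Let $\Lambda\beta(x)=d^{-k}\sum_{f(y)=x}\beta(y)$, counting multiplicities, and let $\omega_{FS}$ be the Fubini–Study form. We use the following facts from [DS10, Chapter 1].

- We have $f_*\mu=\mu$ and $f^*\mu=d^k\mu$. The measure $\mu$ is mixing and gives no mass to proper complex analytic sets.
- Every $\omega_{FS}$-plurisubharmonic function $u$ satisfies $\sup u\le\int u\,d\mu+C$.
- The operator $f_*$ multiplies the mass of a positive closed $(1,1)$-current by $d^{k-1}$.
- The operator $\Lambda$ maps Hölder functions to Hölder functions. For continuous $\beta$ and $x\notin\mathcal E$, we have $\Lambda^n\beta(x)\to\int\beta\,d\mu$.

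The *backward chain* $(x_j)_{j\ge0}$ starts with $x_0$ of law $\mu$ and has transition operator $\Lambda$. Thus $f(x_{j+1})=x_j$, and every $x_j$ has law $\mu$.

A *branch* of length $|g|=n$ is a holomorphic map $g$ with $f^n\circ g=\mathrm{id}$. Its *inner parts* are the branches $f^i\circ g$ for $0\le i<n$. The next two lemmas are proved in the appendices.

**Lemma 2.1.** *For every open ball $B$ meeting $J$, the probability that $\#\{j<n:x_j\in B\}\le cn$ is at most $Ce^{-cn}$.*

**Lemma 2.2.** *Let $o$ lie on no forward image of the critical set. There exist $r>0$ and families $\mathcal G_j$ of branches of length $j$ on $B(o,r)$, with $\mathcal G_0=\{\mathrm{id}\}$, such that:*

- *$f\circ g\in\mathcal G_{j-1}$ and $\|Dg\|\le Cd^{-j/8}$ for $g\in\mathcal G_j$;*
- *the decreasing sequence $\pi_j=d^{-kj}\#\mathcal G_j$ satisfies $\pi_j\ge1/2$ and $\pi_{j-1}-\pi_j\le Cd^{-j/2}$.*

### 2.2 A local model

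Consider pairs $(O,M)$, where $O\subset\mathbb C^k$ is open, $M$ is a closed real-analytic submanifold of $O$, and $\emptyset\ne J\cap O\subset M$. We allow $M=O$. Fix a pair for which $m=\dim M$ is minimal. Since $\mu$ has no atoms, $m\ge1$.

**Lemma 2.3.** *Let $M'\subset M$ be connected, open, and meet $J$. An analytic function on $M'$ that vanishes on $J\cap M'$ is zero.*

*Proof.* Suppose that a nonzero real analytic function vanishes on $J\cap M'$. Let $j\geq1$ be its least order of vanishing at a point of this set. Some derivative of order $j-1$ vanishes on $J\cap M'$ and has nonzero differential at such a point. Its zero set contradicts the minimality of $m$. ∎

Fix $o\in J\cap O$ that is not periodic and satisfies the hypothesis of Lemma 2.2. Almost every point of $J\cap O$ will do.

### 2.3 A Markov partition

Let $K_0$ be a large constant and $t$ be small. Put $B=B(o,t)$ and $B^+=K_0B$. Let $\mathcal S$ be the set of branches on $B^+$ of positive length with the following property: every inner part whose image meets $B^+$ is $1/(4K_0)$-Lipschitz.

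The family $\mathcal S$ is stable under taking inner parts. It contains $g_1\circ g_2$ whenever $g_1,g_2\in\mathcal S$ and $g_2(B^+)\subset B^+$. If $g\in\mathcal S$ and $g(B^+)$ meets $2B$, then $g(B^+)\subset3B$.

As $o$ is not periodic, the shortest return time of $B^+$ to itself tends to infinity as $t\to0$. Hence, for small $t$, all the $\mathcal G_j$ with $j\ge1$ are contained in $\mathcal S$.

**Proposition 2.4.** *There exist an open set $U$ with $B\subset U\subset2B$ and a countable family $(g_\alpha)_{\alpha\in\mathcal A}$ in $\mathcal S$ such that the sets $g_\alpha(U)$ partition $U$ up to a null set. Put $N(\alpha)=|g_\alpha|$, $p_\alpha=d^{-kN(\alpha)}$ and $\nu=\mu|_U/\mu(U)$. Then, for some $\theta>0$,*
$$\nu=\sum_\alpha p_\alpha(g_\alpha)_*\nu,\qquad \sum_\alpha p_\alpha e^{\theta N(\alpha)}<\infty .$$

*Proof.* Let $U_n$ be the component containing $B$ of the union of the sets $g(B)$ with $g\in\mathcal S\cup\{\mathrm{id}\}$ and $|g|\le n$. We show by induction that $U_n\subset2B$.

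Let $W$ be a component of the union of the $g(B)$ with $1\le|g|\le n$, and suppose that $W$ meets $B$. Let $g$ be a shortest branch with $g(B)\subset W$. Then $f^{|g|}(W)$ is connected, contains $B$, and is a union of images of $B$ under branches in $\mathcal S\cup\{\mathrm{id}\}$ of length less than $n$. So it lies in $U_{n-1}\subset2B$. Since $g(2B)$ is a component of $f^{-|g|}(2B)$, we get $W\subset g(2B)$. This set has diameter at most $t/2$, so $W\subset2B$.

Put $U=\bigcup U_n$. If $g\in\mathcal S$ and $g(U)$ meets $U$, then $g(U)\subset U$, by stability under composition. By stability under inner parts, the sets $g(U)$ contained in $U$ are therefore nested or disjoint. Let the $g_\alpha(U)$ be the maximal ones. Since $\mu|_{g(U)}=d^{-k|g|}g_*(\mu|_U)$, it remains to prove that
$$\mu\Big(U\setminus\bigcup_{N(\alpha)\le n}g_\alpha(U)\Big)\le Ce^{-cn}.\tag{2.1}$$

Run the backward chain. At its first visit $s$ to $B$, start a *trial*, which continues as long as $x_{s+j}=g(x_s)$ for some $g\in\mathcal G_j$. If the trial fails, start another at the first visit to $B$ from then on, and repeat.

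Given the past, a trial fails at step $j$ with probability $\pi_{j-1}-\pi_j$. These probabilities decay exponentially and have sum at most $1/2$. So the total duration of the failed trials has an exponential tail. By Lemma 2.1, outside an event of probability $Ce^{-cn}$, some trial started before time $n$ is still running at time $n$. In that case $x_n\in g(B)$ for some $g\in\mathcal S$ with $|g|\le n$. If also $x_n\in U$, then $g(U)\subset U$. This proves (2.1). ∎

For a word $\mathbf a=\alpha_1\dots\alpha_n$, put $g_{\mathbf a}=g_{\alpha_1}\circ\dots\circ g_{\alpha_n}$ and $N(\mathbf a)=\sum N(\alpha_j)$. Write $\mathbf a|j$ for the prefix of length $j$. Under the probability $\mathbf P$, letters are independent with law $(p_\alpha)$. For $C_0$ large, words of length $n$ satisfy
$$\mathbf P(N(\mathbf a)>C_0n)\le e^{-n}.\tag{2.2}$$

### 2.4 Complexification

Near $o$, parametrize $M$ as a graph $\Theta$ over its tangent space $\mathbb R^m$. The inverse of $\Theta$ is the restriction of a map $z\mapsto\pi_1(z-o)+\pi_2\overline{(z-o)}$, with $\pi_1,\pi_2$ complex linear. Each $g_\alpha$ sends $J\cap B^+$ into $J\cap3B$. By Lemma 2.3 it therefore preserves $M$ near $o$. In the coordinate $\Theta$, it extends holomorphically as
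$$x\mapsto\pi_1\big(g_\alpha\Theta(x)-o\big)+\pi_2\overline{\big(g_\alpha\Theta(\bar x)-o\big)} .$$
This extension is defined for $|x|\le cK_0t$ and is bounded by $Ct$.

Let $\Delta(s)$ be the polydisc of radius $s$ in $\mathbb C^m$, and $\Delta=\Delta(1)$. After rescaling, we may thus regard the $g_\alpha$ as holomorphic maps
$$g_\alpha:\Delta(2)\to\Delta(\rho)$$
that preserve real points. By the choice of $K_0$, the constant $\rho$ is as small as we wish. In particular, the $g_\alpha$ are $1/2$-Lipschitz on $\Delta$. The set $K=\operatorname{supp}\nu$ lies in $\overline{\Delta(\rho)}\cap\mathbb R^m$, and no nonzero holomorphic function on $\Delta$ vanishes on it.

Since $\|Df^n\|\le C^n$, we have $\|Dg_{\mathbf a}(0)^{-1}\|\le e^{CN(\mathbf a)}$. The inverse function theorem gives
$$g_{\mathbf a}(\Delta(1/2))\supset g_{\mathbf a}(0)+\Delta(e^{-CN(\mathbf a)}),\qquad \|D^rg_{\mathbf a}^{-1}(g_{\mathbf a}(0))\|\le e^{C_rN(\mathbf a)}.\tag{2.3}$$

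## 3. Orders of magnitude for composition operators

Let $E$ be the Hardy space of $\Delta$ modulo constants. For $\psi=\sum c_Iz^I$, put
$$\|\psi\|^2=\sum_{I\ne0}|c_I|^2,\qquad\|\psi\|_{1/2}^2=\sum_{I\ne0}4^{-|I|}|c_I|^2,\qquad\iota(\psi)=\log\frac{\|\psi\|}{\|\psi\|_{1/2}}\ge\log2 .$$
For a finite-dimensional subspace $W$, let $\iota(W)$ be the maximum of $\iota$ on $W\setminus\{0\}$. Put $T_{\mathbf a}\psi=\psi\circ g_{\mathbf a}$. These operators are injective.

**Lemma 3.1.**

*(a) We have $\|T_\alpha\psi\|\le\|\psi\|_{1/2}\le\|\psi\|/2$. The union of the images of the unit ball under the $T_\alpha$ is relatively compact.*

*(b) We have $\|T_{\mathbf a}\psi\|\ge e^{-C\iota(\psi)N(\mathbf a)}\|\psi\|$.*

*(c) We have $\|\bigwedge^qT_\alpha\|\le\exp(-cq^{1+1/m})$.*

*(d) For every $\lambda$ there exist $\kappa>0$ and $z_0,\dots,z_r\in K$ such that $\max_i|\psi(z_i)-\psi(z_0)|\ge2\kappa\|\psi\|$ whenever $\iota(\psi)\le\lambda$.*

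*Proof.* (a) For small $\rho$, the Cauchy–Schwarz inequality gives $\sup_{\Delta(\rho)}|\psi-\psi(0)|\le\|\psi\|_{1/2}$. So $T_\alpha(\psi-\psi(0))$ is bounded by this quantity on $\Delta(2)$.

(b) Let $x=g_{\mathbf a}(0)$. The function $\log\sup_{x+\Delta(s)}|\psi-\psi(x)|$ is convex in $\log s$. It is at most $\log\|\psi\|+C$ at $s=0.9$, and at least $\log\|\psi\|_{1/2}$ at $s=0.6$. For $s\le1/2$ it is therefore at least $\log\|\psi\|-C\iota(\psi)\log(1/s)$. Now use (2.3).

(c) On functions vanishing to order $j$ at $0$, the norm of $T_\alpha$ is at most $2^{-j}$. This subspace has codimension less than $j^m$. So the $i$-th singular value is at most $2^{-\lfloor i^{1/m}\rfloor}$.

(d) The set $\{\|\psi\|\le1,\ \|\psi\|_{1/2}\ge e^{-\lambda}\}$ is weakly compact, and none of its elements is constant on $K$. ∎

For every $L$ we choose words $\mathbf b_0,\dots,\mathbf b_r$ of length $L$ such that $g_{\mathbf b_i}(\Delta)$ lies within $C2^{-L}$ of $z_i$. We call them the *test words* for $\lambda$.

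Let $W$ have dimension $q$, and let $\alpha_1\alpha_2\dots$ be a word. Put $W_j=T_{\alpha_1\dots\alpha_j}W$ and
$$\ell_j=-\log|\det(T_{\alpha_j}:W_{j-1}\to W_j)| .$$
Parts (a) and (b) give
$$\iota(W_{j-1})\le\ell_j,\qquad\sum_{i<j\le i'}\ell_j\le Cq\,\iota(W_i)\sum_{i<j\le i'}N(\alpha_j).\tag{3.1}$$

**Lemma 3.2.** *(a) Let $W$ be a finite-dimensional normed space of holomorphic functions on $\Delta(2)$. For unit vectors $\psi\in W$ and words of length $n$,*
$$\mathbf P\Big(\inf_{g_{\mathbf a}(\Delta)}|\psi|\le e^{-Cn}\Big)\le Ce^{-cn}.$$

*(b) Let $F\ne0$ belong to $W^{\otimes p}$. For independent words of length $n$,*
$$\mathbf P\big(|F(g_{\mathbf a_1}(0),\dots,g_{\mathbf a_p}(0))|\le e^{-Cn}\big)\le Ce^{-cn}.$$

*Proof.* (a) If $\psi$ is close to a constant, there is nothing to prove. So assume that its norm in $E$ is bounded below. Put $\psi_j=T_{\mathbf a|j}\psi$. When $N(\mathbf a)\le C_0n$, (3.1) shows that $\|\psi_j\|\ge e^{-Cn}$ for all $j\le n$. It also shows that $\iota(\psi_j)\le\lambda$ for at least half of these $j$, where $\lambda$ is a constant.

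At such a time, $|\psi_j(z_i)|\ge\kappa\|\psi_j\|$ for some $i$. For a fixed large $L$, we get $|\psi_j|\ge\kappa\|\psi_j\|/2$ on $g_{\mathbf b_i}(\Delta)$. The conditional probability that $\mathbf b_i$ comes next is bounded below. There are at least $n/(4L)$ disjoint such attempts, and one success suffices. Together with (2.2), this proves (a).

(b) Apply (a) to one variable at a time. ∎

## 4. Reduction to finite-dimensional spaces of phases

### 4.1 The local estimate

**Proposition 4.1.** *Let $n_0\ge0$, and write $\tilde\varphi=\varphi\circ f^{n_0}$. Let $\Phi$ be a finite-dimensional space of real polynomials such that $\tilde\varphi$ is nonconstant on $J\cap U$ for every $\varphi\in\Phi\setminus\{0\}$. For every Hölder function $\chi$ there exist $C,\varepsilon>0$ such that*
$$\Big|\int e^{iR\tilde\varphi}\chi\,d\nu\Big|\le CR^{-\varepsilon}\qquad(R\ge1,\ \|\varphi\|=1).$$

We first deduce the main results.

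*Proof of Theorem 1.1.* Let $\beta\ge0$ be smooth, supported in $B$, and positive at $o$. For each $x\notin\mathcal E$, some $\Lambda^n\beta$ is positive near $x$. By a partition of unity, we may assume that $\Lambda^{n_0}\beta>0$ on the support of $\chi$. Then
$$\int e^{i\varphi}\chi\,d\mu=\int e^{i\tilde\varphi}\,\beta\cdot\Big(\frac{\chi}{\Lambda^{n_0}\beta}\Big)\circ f^{n_0}\,d\mu .$$
Since $f^{n_0}(J\cap U)$ has positive measure, Proposition 4.1 applies. ∎

*Proof of Theorem 1.2.* If $\mu$ charges a hyperplane, its projection to the normal line has an atom. By Wiener's theorem, condition 2 then fails. If $\mu$ charges no hyperplane, apply Theorem 1.1 to linear phases. When $J\cap\mathcal E=\emptyset$, take $\chi=1$ on $J$. In general, approximate $1$ in $L^1(\mu)$ by admissible cutoffs $\chi\geq0$. ∎

*Proof of Theorem 1.3.* For the first assertion, apply Proposition 4.1 with $n_0=0$ to the linear functions on the affine span of $J\cap U$.

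For the second, let $Z\subset\mathbb R^{2k}$ be an irreducible real algebraic set of positive measure and of minimal dimension. Suppose that $Z\ne\mathbb R^{2k}$. The Zariski closures $Z_n$ of $f^n(Z)\cap\mathbb C^k$ are irreducible, have dimension at most $\dim Z$, and satisfy $\mu(Z_n)\ge\mu(Z)$. Distinct ones intersect in null sets, so there are finitely many. By ergodicity their union has full measure, so it contains $J\cap\mathbb C^k$. ∎

### 4.2 Polynomial approximation

We now fix the data of Proposition 4.1. In our coordinates, $\tilde\varphi=P_\varphi/Q$, where $P_\varphi$ and $Q\not\equiv0$ are holomorphic on $\Delta(2)$, and $P_\varphi$ is linear in $\varphi$.

Call a word $\mathbf a$ of length $n$ *regular* if $N(\mathbf a)\le C_0n$ and $|Q|\ge e^{-C_0n}$ on $g_{\mathbf a|\lfloor n/2\rfloor}(\Delta)$. Enlarging $C_0$, Lemma 3.2 shows that irregular words have probability at most $Ce^{-cn}$. If $\mathbf a$ is regular and $\|\varphi\|=1$, then
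$$\|\tilde\varphi\circ g_{\mathbf a|j}\|\le Ce^{C_0n}\qquad(n/2\le j\le n).\tag{4.1}$$

**Proposition 4.2.** *Let $\kappa_0,\kappa_1>0$ be small. Put $n=\lfloor\kappa_0\log R\rfloor$ and $n_1=\lfloor\kappa_1n\rfloor$. There exist $q,M_0,c>0$ such that, for large $R$ and $\|\varphi\|=1$,*
$$\Big|\int e^{iR\tilde\varphi}\chi\,d\nu\Big|\le C\sum_{\mathbf c\in\mathcal C}\mathbf P(\mathbf c)\sum_{\substack{\mathbf a\in\mathcal A^n\\ \mathbf{ac}\ \mathrm{regular}}}\mathbf P(\mathbf a)\Big|\int e^{i\eta_{\mathbf a\mathbf c}}\,d\nu\Big|+R^{-c}.$$
*Here $\mathcal C$ is a prefix-free family of words of length less than $2n_1$, with $\mathbf P(\mathbf c)\ge d^{-2kC_0n_1}$. Each $\eta_{\mathbf{ac}}$ belongs to a $q$-dimensional space $W_{\mathbf c}\subset E$ of real functions, with $\iota(W_{\mathbf c})\le M_0$, and*
$$\|\eta_{\mathbf{ac}}\|\le R^3,\qquad\|\eta_{\mathbf{ac}}-R\tilde\varphi\circ g_{\mathbf{ac}}\|\le R^{-1}.$$

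*Proof.* Let $\mathcal P$ be the space of real polynomials of degree at most $D$, modulo constants. Put $W_{\mathbf c}=T_{\mathbf c}\mathcal P$. By (3.1), there is $M_0=M_0(D)$ with the following property: every word of length $2n_1$ with $N\le2C_0n_1$ has a prefix $\mathbf c$, of length in $[n_1,2n_1)$, such that $\iota(W_{\mathbf c})\le M_0$. Let $\mathcal C$ consist of the shortest such prefixes. By (2.2), it has mass at least $1-e^{-2n_1}$.

Decompose $\nu$ along the words $\mathbf{ac}$, freeze $\chi$ on each $g_{\mathbf a}(K)$, and discard irregular words. The total error is at most $R^{-c}$.

For the remaining words, (4.1) gives $\|R\tilde\varphi\circ g_{\mathbf a}\|\le R^2$. Replace this function by its Taylor polynomial of degree $D$ at $g_{\mathbf c}(0)$, and let $\eta_{\mathbf{ac}}$ be the composition of that polynomial with $g_{\mathbf c}$. The error on $g_{\mathbf c}(\Delta)$ is at most $C_DR^22^{-n_1D}$. This is less than $R^{-1}$ if $D$ is large in terms of $\kappa_0\kappa_1$. ∎

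## 5. Flattening

### 5.1 A key theorem

**Theorem 5.1.** *Given $q,M_0,\varepsilon$, there is $\tau>0$ such that the following holds for large $R$. Let $W\subset E$ be a $q$-dimensional space of real functions with $\iota(W)\le M_0$. Then*
$$\Big\{\psi\in W:\ \|\psi\|\le R,\ \Big|\int e^{i\psi}d\nu\Big|\ge R^{-\tau}\Big\}$$
*can be covered by $R^\varepsilon$ balls of radius $1$.*

Identify $W^*$ isometrically with $\mathbb R^q$. An infinite random word $\omega=\alpha_1\alpha_2\dots$ codes a point $z$ of law $\nu$. Let $X(\omega)\in W^*$ be the functional $\psi\mapsto\psi(z)-\psi(0)$, and let $\sigma$ be its law. Then $|X|\le1$ and $|\hat\sigma(\psi)|=|\int e^{i\psi}d\nu|$.

**Lemma 5.2.** *Given $q,M_0,\varepsilon$, there is $\delta>0$ such that the following holds for large $R$. If $A,A'$ are finite unions of cubes of the grid $R^{-1}\mathbb Z^q$, and $|A|\le R^{-\varepsilon}$, then*
$$Z:=\int_A\sigma(A'-y)\,dy\le R^{-\delta}\max(|A|,|A'|).$$

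*Proof.* Suppose not. Give $(Y,\omega)$ the law obtained by normalizing the restriction of $\mathrm{Leb}\otimes\mathbf P$ to $\{y\in A,\ y+X(\omega)\in A'\}$. Expectations below refer to this law. Put $Y'=Y+X$.

The relative entropy of $(Y,\omega)$ with respect to $\mathrm{Unif}(A)\otimes\mathbf P$ is at most $\delta\log R$. The same holds for $(Y',\omega)$ and $\mathrm{Unif}(A')\otimes\mathbf P$. Put $T=\lceil\log_2R\rceil$, and fix a small $\varepsilon'>0$.

*Step 1: large losses of volume contribute little.* Let $\ell_j$ be as in (3.1), for $1\le j\le T$. Put $n_\lambda=\#\{j:\ell_j>\lambda\}$. The variational inequality for relative entropy gives, for $h\ge0$,
$$\mathbb E\sum_jN(\alpha_j)1_{N(\alpha_j)>h}\le C(\delta+e^{-\theta h/2})T .\tag{5.1}$$
In particular, $\mathbb E\sum\ell_j\le CT$ by (3.1).

Let $\lambda\ge M_0$. A maximal run of indices with $\ell_j>\lambda$ either starts at $j=1$ or follows an index $j'$ with $\iota(W_{j'-1})\le\ell_{j'}\le\lambda$. Apply (3.1) to each run together with this preceding index. (The resulting self-improvement is the one in Gehring's lemma.) Using (5.1) with $h=4\theta^{-1}\log\lambda$, we obtain
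$$\mathbb E\sum_j\ell_j1_{\ell_j>\lambda}\le C\lambda\big(\log\lambda\cdot\mathbb En_\lambda+\delta T+\lambda^{-2}T\big).$$

Now $\sum_i2^i\,\mathbb En_{2^i}\le CT$, whereas $\sum1/i$ diverges. So there is $\lambda=2^i$ between $\max(M_0,1/\varepsilon')$ and a constant $\lambda_1=\lambda_1(q,M_0,\varepsilon')$ such that $i2^i\,\mathbb En_\lambda\le\varepsilon'T$. For small $\delta$, we get
$$\mathbb E\sum_j\ell_j1_{\ell_j>\lambda}+\lambda\,\mathbb En_\lambda\le C\varepsilon'T.\tag{5.2}$$

*Step 2: the conditional laws are almost translation invariant.* Let $\varrho_{\mathbf a}$ and $\varrho'_{\mathbf a}$ be the laws of $Y$ and $Y'$, given that $\omega$ begins with $\mathbf a$. Let $G_{\mathbf a}$ be the centered Gaussian law on $W^*$ with covariance form $\psi\mapsto S^2\|T_{\mathbf a}\psi\|^2$, where $S$ is a large constant. Take the test words $\mathbf b_i$ for $\lambda_1$, with $L$ large and $2^{-L}\le S^{-2}$.

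By the chain rule, the relative entropy of the next $L$ letters given $(Y,\omega|j)$, with respect to $\mathbf P$, has expected sum over $j$ at most $L\delta\log R$. The same holds with $Y'$. Pinsker's inequality therefore shows that
$$\|\varrho_{\mathbf{ab}_i}-\varrho_{\mathbf a}\|_1+\|\varrho'_{\mathbf{ab}_i}-\varrho'_{\mathbf a}\|_1\le S^{-2}\qquad(0\le i\le r)\tag{5.3}$$
for $\mathbf a=\omega|j$, except at a set of times $j$ of expected size at most $\varepsilon'T/\lambda_1$. This requires only that $\delta$ be small in terms of the preceding choices.

Suppose that (5.3) holds and that $\iota(T_{\mathbf a}W)\le\lambda_1$. Use coordinates in which $G_{\mathbf a}$ is standard, and let $u$ be the density of $\varrho_{\mathbf a}*G_{\mathbf a}$. Let $x_i\in W^*$ be the functional $\psi\mapsto\psi(g_{\mathbf{ab}_i}(0))-\psi(0)$, and put $v_i=x_i-x_0$. By Lemma 3.1(d),
$$|v_i|\le C/S,\qquad\max_i|\langle v_i,\zeta\rangle|\ge\kappa|\zeta|/S\quad\text{for all }\zeta .$$

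Given the prefix $\mathbf{ab}_i$, we have $|Y'-Y-x_i|\le2^{-L}$. By (5.3), each $u(\cdot-x_i)$ is thus within $CS^{-2}$ of $\varrho'_{\mathbf a}*G_{\mathbf a}$ in $L^1$. Hence $\|u(\cdot-v_i)-u\|_1\le CS^{-2}$. Since $\|D^2u\|_1\le C$, it follows that $\|\partial_{v_i}u\|_1\le CS^{-2}$. Therefore $\|\nabla u\|_1\le C(\lambda_1)/S$.

The function $-\nabla\log u$ is a conditional expectation of a standard Gaussian vector, so $\int|\nabla\log u|^4u\le C$. By Hölder's inequality, the Fisher information satisfies
$$I(u)=\int|\nabla\log u|^2u\le C(\lambda_1)S^{-2/3}.\tag{5.4}$$

*Step 3: telescoping.* Write $h$ for differential entropy, and put $h_j=\mathbb E\,h(\varrho_{\omega|j}*G_{\omega|j})$. Then $h_0\ge0$. The Gaussian $G_{\omega|T}$ has size at most $S/R$, and $A$ is a union of grid cubes. Hence $h_T\le\log|A|+O(1)$.

By data processing, $h_{j-1}-h_j$ is at most the mutual information of $Y$ and $\alpha_j$ given $\omega|(j-1)$, plus $\mathbb Ee_j$, where
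$$e_j=h(\varrho_{\omega|j}*G_{\omega|j-1})-h(\varrho_{\omega|j}*G_{\omega|j}).$$
The mutual informations add up to at most $\delta\log R$.

We have two bounds for $e_j$. First, $e_j\le h(G_{\omega|j-1})-h(G_{\omega|j})=\ell_j$, again by data processing. Second, in coordinates where $G_{\omega|j}$ is standard, the covariance of $G_{\omega|j-1}$ is at most $e^{2\ell_j}\mathrm{Id}$. De Bruijn's identity and the monotonicity of Fisher information then give $e_j\le e^{2\ell_j}I(u)$.

Use the second bound and (5.4) when $\ell_j,\ell_{j+1}\le\lambda$ and (5.3) holds. Use the first bound otherwise. With (5.2), we obtain
$$\varepsilon\log R\le\delta\log R+C\varepsilon'T+C(\lambda_1)S^{-2/3}T+O(1).$$
Choosing $\varepsilon'$, then $S$, then $\delta$ gives a contradiction. ∎

*Proof of Theorem 5.1.* Let $\beta$ be a smooth, compactly supported probability density with $|\hat\beta|\ge1/2$ on the ball of radius $2$. Put $F_p=\sigma^{*p}*R^q\beta(R\,\cdot)$. We claim that, for some $\delta'>0$,
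$$\|F_{p+1}\|_2^2\ge R^{\varepsilon/2}\quad\Longrightarrow\quad\|F_{p+1}\|_2\le R^{-\delta'}\|F_p\|_2 .$$

Suppose not. Let $F_p^*$ be equal on each grid cube to the supremum of $F_p$ on that cube. It is bounded by a sum of boundedly many translates of $F_p$, so it has comparable $L^1$ and $L^2$ norms. We have $\|F_{p+1}\|_2^2\le\langle F_p^**\sigma,F^*_{p+1}\rangle$, and the values below $1$ contribute $O(1)$.

A dyadic decomposition therefore gives level sets $A$ of $F_p^*$ and $A'$ of $F_{p+1}^*$, at heights $s$ and $s'$, such that
$$ss'Z\ge R^{-3\delta'}\|F_p\|_2^2 .$$
Moreover,
$$s^2|A|+s'^2|A'|\le C\|F_p\|_2^2,\qquad s|A|\le C,\qquad Z\le\min(|A|,|A'|).$$
These inequalities imply $Z\ge cR^{-6\delta'}\max(|A|,|A'|)$ and $|A|\le CR^{6\delta'-\varepsilon/2}$. For small $\delta'$, this contradicts Lemma 5.2 and proves the claim.

Since $\|F_0\|_2^2\le CR^q$, we get $\|F_p\|_2^2\le R^{\varepsilon/2}$ for a bounded $p$. By Plancherel's theorem,
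$$\int_{|\psi|\le2R}|\hat\sigma|^{2p}\le CR^{\varepsilon/2}.$$
The function $\hat\sigma$ is $1$-Lipschitz. So a $1$-separated set in $\{|\psi|\le R\}$ on which $|\hat\sigma|\ge R^{-\tau}$ has at most $CR^{\varepsilon/2+(2p+q)\tau}$ points. Take $\tau$ small. ∎

### 5.2 Conclusion, assuming non-concentration

Let $C_1,c_1$ be the constants of Theorem 6.1 below. Choose $\kappa_0$ such that $2/R\le e^{-2C_1n}$. Choose $\kappa_1$ such that $\mathbf P(\mathbf c)\ge e^{-c_1n/2}$ for $\mathbf c\in\mathcal C$.

Fix $\mathbf c\in\mathcal C$ and a ball of radius $1$ in $W_{\mathbf c}$. Apply Theorem 6.1 to words of the same length as $\mathbf{ac}$. The probability of those $\mathbf a$ for which $\mathbf{ac}$ is regular and $\eta_{\mathbf{ac}}$ lies in this ball is at most
$$\mathbf P(\mathbf c)^{-1}e^{-c_1n}\le CR^{-c_1\kappa_0/2}.$$

Apply Theorem 5.1 at scale $R^3$, with $\varepsilon=c_1\kappa_0/12$. Outside $R^{c_1\kappa_0/4}$ such balls, we have $|\int e^{i\eta_{\mathbf{ac}}}d\nu|\le R^{-3\tau}$. Hence each inner sum in Proposition 4.2 is at most $R^{-3\tau}+CR^{-c_1\kappa_0/4}$. This proves Proposition 4.1. ∎

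## 6. Non-concentration of the phases

### 6.1 Statement

**Theorem 6.1.** *There exist $C_1,c_1>0$ such that, for all large $n$, all unit vectors $\varphi\in\Phi$ and all $w\in E$,*
$$\mathbf P\big(\mathbf a\in\mathcal A^n\text{ is regular and }\|\tilde\varphi\circ g_{\mathbf a}-w\|\le e^{-C_1n}\big)\le e^{-c_1n}.$$

Call a quantity *negligible* if it is $O(e^{-Cn})$ for every $C$. Suppose that the theorem fails. Along a sequence $n\to\infty$, we then have unit vectors $\varphi_n$ and sets $A_n$ of regular words such that $\mathbf P(A_n)=e^{-o(n)}$ and
$$\max_{\mathbf a,\mathbf b\in A_n}\|\tilde\varphi_n\circ g_{\mathbf a}-\tilde\varphi_n\circ g_{\mathbf b}\|\quad\text{is negligible}.\tag{6.1}$$

A *linear system* is a finite-dimensional subspace $V\subset E$ such that $T_\alpha V=V$ for all $\alpha$. We allow $V=0$. Nonzero linear systems do occur, for example for Lattès maps.

### 6.2 Concentration produces linear systems

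**Lemma 6.2.** *For every $\lambda\ge2C_0$ there is a linear system $V$ such that, for large $n$ and all $\mathbf a\in A_n$,*
$$\operatorname{dist}(\tilde\varphi_n\circ g_{\mathbf a},V)\le e^{-\lambda n}.$$

*Proof.* For a linear system $V$, put $\mathcal L(V)=\sum_\alpha p_\alpha\log|\det T_\alpha|_V|$. By Lemma 3.1(c), the linear systems with $\mathcal L(V)\ge-16\lambda\dim V$ have bounded dimension. Choose one of maximal dimension.

The $T_\alpha$ act injectively on $E/V$, and Lemma 3.1(a),(c) remain valid there as bounds in terms of the quotient norm $|\cdot|$. Suppose that the conclusion fails. By (6.1), along a subsequence, the classes $w_j(\mathbf a)$ of $\tilde\varphi_n\circ g_{\mathbf a|j}$ satisfy $|w_n(\mathbf a)|\ge e^{-\lambda n}/2$ for all $\mathbf a\in A_n$.

*Step 1: choosing a time.* Say that $j$ is *slow* for $\mathbf a$ if
$$|w_{j-L}(\mathbf a)|\le e^{16\lambda L}|w_j(\mathbf a)|\quad\text{whenever }j-L\ge n/2 .$$
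The sequence $\log|w_j|$ is decreasing. By (4.1), it drops by at most $2\lambda n$ between the times $n/2$ and $n$. Cover the times that are not slow by disjoint intervals on which the inequality fails. This shows that there are at most $n/8$ such times. So at least half of the times in $(3n/4,n]$ are slow, up to rounding.

The law $\mathbf P(\cdot\mid A_n)$ has relative entropy $o(n)$ with respect to $\mathbf P$. Apply the chain rule, revealing the letters from right to left, and let $L_n\to\infty$ slowly. We find a time $j>3n/4$ and a suffix $\mathbf e=\alpha_{j+1}\dots\alpha_n$ such that, conditionally on $A_n$ and $\mathbf e$:

- the law of $(\alpha_j,\alpha_{j-1},\dots,\alpha_{j-L_n+1})$ is within $o(1)$ of $\mathbf P$ in total variation;
- the time $j$ is slow with probability at least $1/4$.

Let $A_n'$ be the set of words of $A_n$ with suffix $\mathbf e$ for which $j$ is slow.

*Step 2: the normalized classes have a common limit.* By slowness and Lemma 3.1(a), the vectors $w_j(\mathbf a)/|w_j(\mathbf a)|$, for $\mathbf a\in A'_n$, lie in a fixed compact set.

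Choose any $\mathbf a,\mathbf b\in A'_n$ for each $n$, and put
$$\zeta_n=\frac{\tilde\varphi_n\circ g_{\mathbf a|j}-\tilde\varphi_n\circ g_{\mathbf b|j}}{\max(|w_j(\mathbf a)|,|w_j(\mathbf b)|)} .$$
By (6.1), $\|T_{\mathbf e}\zeta_n\|$ is negligible. By (2.3), every derivative of $\zeta_n$ of positive order at $g_{\mathbf e}(0)$ tends to zero.

The component of $\zeta_n$ orthogonal to $V$ is precompact. The component in $V$ is then bounded, because jets of some fixed order determine the elements of $V$, uniformly on $\overline{\Delta(\rho)}$. So $(\zeta_n)$ is precompact. Every limit has all its derivatives zero at some point, so $\zeta_n\to0$.

Along a subsequence, therefore, $w_j(\mathbf a)/|w_j(\mathbf a)|$ tends to a unit vector $v\in E/V$, uniformly in $\mathbf a\in A'_n$.

*Step 3: an invariant subspace.* For an infinite word $\omega=\beta_1\beta_2\dots$, let $\mathcal T(\omega)$ be the space of $w\in E/V$ such that, for every $L$,
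$$w=T_{\beta_1}\cdots T_{\beta_L}w^{(L)},\qquad\text{with}\quad\limsup_{L\to\infty}\frac1L\log|w^{(L)}|\le16\lambda .$$
Lemma 3.1(c) bounds $\dim\mathcal T(\omega)$ independently of $\omega$. Also, $\mathcal T(\beta\omega)=T_\beta\mathcal T(\omega)$.

Take weak limits of the vectors $w_{j-L}/|w_j|$. By Steps 1 and 2, for each $L$, with probability at least $1/4$ the preimages $v^{(1)},\dots,v^{(L)}$ exist and satisfy $|v^{(i)}|\le e^{16\lambda i}$. These events decrease with $L$, so $\mathbf P(v\in\mathcal T(\omega))\ge1/4$.

Consider the subspaces $W$ of maximal dimension among those with $p(W):=\mathbf P(W\subset\mathcal T(\omega))>0$. This dimension is positive. Distinct such subspaces give events with null intersection, so at most one has $p(W)>1/2$. On the other hand, the conditional probability of $W\subset\mathcal T(\omega)$, given the first $L$ letters, is either zero or the value of $p$ at the corresponding preimage of $W$. By Lévy's zero-one law, $p$ takes values arbitrarily close to $1$.

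Hence there is a unique such $W$ with $p(W)=1$, and $T_\beta W=W$ for all $\beta$. The law of large numbers gives
$$\sum_\beta p_\beta\log|\det T_\beta|_W|\ge-16\lambda\dim W .$$
The preimage of $W$ in $E$ contradicts the maximality of $V$. ∎

### 6.3 Polynomial phases are not rational in linear coordinates

Choose a linear system $V$ for which the generic rank $s$ of the differentials of its elements is maximal. Let $u=(u_1,\dots,u_e)$ represent a basis of $V$, ordered so that
$$\Upsilon=du_1\wedge\dots\wedge du_s\not\equiv0 .$$
If $V=0$, we put $\Upsilon=1$. We have $u\circ g_{\mathbf a}=\gamma_{\mathbf a}\circ u$, where $\gamma_{\mathbf a}$ is an invertible affine map. By Lemma 3.1(b), the coefficients of $\gamma_{\mathbf a}^{\pm1}$ are at most $e^{CN(\mathbf a)}$.

**Lemma 6.3.** *No nonzero $\varphi\in\Phi\otimes\mathbb C$ satisfies an identity*
$$P(u)\,d\tilde\varphi=\sum_iP_i(u)\,du_i,$$
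*where $P,P_i$ are polynomials and $P(u)\not\equiv0$.*

*Proof.* Suppose that such an identity holds. Fix a letter $\alpha$, and put $F_j=\tilde\varphi\circ f^{jN(\alpha)}$. On the real cube $\Delta\cap\mathbb R^m$, this is a quotient of analytic functions, and $F_j\circ g_\alpha^j=\tilde\varphi$.

Transport the identity by $g_\alpha^j$ and continue it analytically. We get $p_j\,dF_j=t_j\Omega_j$ on the whole cube. Here $p_j$ and $\Omega_j$ are unit vectors in fixed finite-dimensional spaces of analytic functions and $1$-forms. The scalar $t_j$ is nonzero, because $\tilde\varphi$ is nonconstant. Pass to a subsequence along which $p_j$, $\Omega_j$ and $t_j/|t_j|$ converge.

By Lemma 2.3, there is a small ball $M'\subset M$ meeting $J$ on whose closure $\lim p_j$ does not vanish. Uniformly on $M'$, outside the polar set of $F_j$,
$$F_j=c_j+t_j(\psi+o(1)),$$
where $\psi$ is analytic and nonconstant. By Lemma 2.3 again, $\psi$ is nonconstant on $J\cap M'$. So there exist $\zeta\in\mathbb C$ and two nonempty open subsets $J_1,J_2$ of $J$ such that, for large $j$,
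$$\operatorname*{ess\,sup}_{J_1}\operatorname{Re}(\zeta F_j)<\operatorname*{ess\,inf}_{J_2}\operatorname{Re}(\zeta F_j).\tag{6.2}$$

By mixing, the laws of $\operatorname{Re}(\zeta F_j)$ on $J_1$ and on $J_2$ both converge to the law of $\operatorname{Re}(\zeta\varphi)$ under $\mu$. By (6.2), this law is a point mass. But then $\operatorname{Re}(\zeta F_j)$ is constant almost everywhere, which contradicts (6.2). ∎

### 6.4 End of the proof

Let $h=\dim\Phi$ and $p=h+1$. Fix a basis of $\Phi$. After passing to a subsequence and rescaling by bounded factors, we may assume that the first coordinate of $\varphi_n$ equals $1$.

Given $x=(x_1,\dots,x_p)\in\Delta^p$ outside the polar sets, and $r\ge1$, consider a system $(S_r)$ with the following unknowns:

- an element $\varphi\in\Phi\otimes\mathbb C$ with first coordinate $1$;
- invertible affine maps $\gamma_i$, for $2\le i\le p$;
- invertible $r$-jets $\sigma_i$ sending $x_1$ to $x_i$, for $2\le i\le p$.

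The equations require that
$$d\tilde\varphi\wedge\Upsilon,\qquad u\circ\sigma_i-\gamma_i\circ u,\qquad d(\tilde\varphi\circ\sigma_i-\tilde\varphi)$$
vanish to order $r$ at $x_1$. We include the inverses of $\gamma_i$ and $\sigma_i$ among the unknowns. The system is then polynomial in the unknowns and in the data $\mathbf j(x)$, which consist of the $r$-jets at the points $x_i$ of $u$ and of a basis of phases.

**Approximate solutions.** Let $\mathbf a_1,\dots,\mathbf a_p\in A_n$, and put $x_i=g_{\mathbf a_i}(0)$. Take
$$\varphi=\varphi_n,\qquad\gamma_i=\gamma_{\mathbf a_i}\gamma_{\mathbf a_1}^{-1},\qquad\sigma_i=g_{\mathbf a_i}\circ g_{\mathbf a_1}^{-1}.$$
By regularity and (2.3), all unknowns and data are at most $e^{C_rn}$. The second equation holds exactly. The third holds up to a negligible error, by (6.1).

The first also holds up to a negligible error. Indeed, if $v$ belongs to any linear system, maximality of $s$ gives $dv\wedge g_{\mathbf a}^*\Upsilon=0$. By Lemma 6.2, the derivatives of $g_{\mathbf a}^*(d\tilde\varphi_n\wedge\Upsilon)$ at $0$ are therefore $O(e^{-\lambda n})$ for every $\lambda$. Now use (2.3).

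**Exact solutions.** Let $\mathcal Y$ be the Zariski closure of the image of $\mathbf j$. It is irreducible. By Chevalley's theorem, there is a polynomial $F$, not identically zero on $\mathcal Y$, such that one of the following holds on $\mathcal Y$:

1. $(S_r)$ is solvable only where $F=0$;
2. $(S_r)$ is solvable wherever $F\ne0$.

In case 1, the Nullstellensatz places a power of $F$ in the ideal generated by the equations of $(S_r)$ and of $\mathcal Y$. Hence $F(\mathbf j(x))$ is negligible for every tuple in $A_n^p$. After clearing denominators, $F\circ\mathbf j$ is a function of the kind considered in Lemma 3.2(b). Since $\mathbf P(A_n)^p=e^{-o(n)}$, this is impossible.

So case 2 holds for every $r$. For almost every $x$, all the systems $(S_r)$ are therefore solvable. A decreasing sequence of nonempty constructible sets over $\mathbb C$ has a common point, so we can choose $(\varphi,\gamma_2,\dots,\gamma_p)$ independently of $r$. In particular $d\tilde\varphi\wedge\Upsilon\equiv0$.

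Near a point $y$ with $\Upsilon(y)\ne0$, the image of $(u,\tilde\varphi)$ is then a germ $\Gamma_y$ of an $s$-dimensional submanifold. Extend each $\gamma_i$ by letting it act on the last coordinate as the translation by $\tilde\varphi(x_i)-\tilde\varphi(x_1)$. The equations say that $\gamma_i\Gamma_{x_1}$ and $\Gamma_{x_i}$ agree to all orders. Hence
$$\gamma_i\Gamma_{x_1}=\Gamma_{x_i}\qquad(2\le i\le p).\tag{6.3}$$

**Infinitesimal symmetries.** The tuples $(\varphi,x,\gamma_2,\dots,\gamma_p)$ satisfying $d\tilde\varphi\wedge\Upsilon\equiv0$ and (6.3) form an analytic set. Its projection to $\Delta^p$ has full measure. By Sard's theorem, this projection is a submersion on some smooth piece.

Consider a generic fibre of that piece on which $\varphi$ and $x_1$ are fixed. Since $\varphi$ has $h-1$ free coordinates, the projection of the fibre to $(x_2,\dots,x_p)$ has corank at most $h-1$. As $p-1=h$, its projection to some single $x_i$ is a submersion.

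We thus have a holomorphic family $\gamma(\tau)$ with $\gamma(\tau)\Gamma_{x_1}=\Gamma_{y(\tau)}$, where $\tau\mapsto y(\tau)$ is a submersion. Differentiate $\gamma(\tau)\gamma(0)^{-1}$ at $\tau=0$. This gives affine vector fields tangent to $\Gamma_{y(0)}$, which span its tangent space and have constant last coordinate. Choose $s$ of them that are independent at the base point.

On $\Gamma_{y(0)}$, the function $\tilde\varphi$ is a function of $u_1,\dots,u_s$. Tangency gives an invertible linear system
$$\sum_{l=1}^sa_{il}(u)\,\frac{\partial\tilde\varphi}{\partial u_l}=c_i\qquad(1\le i\le s),$$
with $a_{il}$ affine and $c_i$ constant. By Cramer's rule, $d\tilde\varphi$ satisfies an identity excluded by Lemma 6.3. If $s=0$, the identity is simply $d\tilde\varphi=0$. This contradiction proves Theorem 6.1. ∎

## Appendix A. Recurrence of the backward chain

*Proof of Lemma 2.1.* Let $\Lambda$ act on $(1,1)$-currents as $d^{-k}f_*$. It commutes with $dd^c$ and divides masses by $d$. Write
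$$d^j\Lambda^j\omega_{FS}=\omega_{FS}+dd^cu_j,\qquad\int u_j\,d\mu=0 .$$
The functions $u_j$ are continuous, because $f$ is finite. They are bounded above by a common constant $C_2$, and $\Lambda u_j=(u_{j+1}-u_1)/d$.

Put $V=\sum_{j\ge0}d^{-j/2}(C_2-u_j)\ge0$. Then $V\in L^1(\mu)$ and $\Lambda V\le d^{-1/2}V+C$. Iterating, we get
$$\Lambda^LV\le d^{-1/2}V+C_3\qquad(L\ge1).$$

Choose a smooth $\beta$ with $0\le\beta\le1_B$ and $b=\int\beta\,d\mu>0$. For small $\epsilon$, the forms $\omega_{FS}\pm\epsilon\,dd^c\beta$ are positive. So the functions $u_j\pm\epsilon d^j(\Lambda^j\beta-b)$ are $\omega_{FS}$-plurisubharmonic with mean zero, and are therefore at most $C_2$. It follows that
$$|\Lambda^j\beta-b|\le\epsilon^{-1}d^{-j/2}V .$$

Take $H=2C_3/(1-d^{-1/2})$, and then $L$ such that $\Lambda^L\beta\ge b/2$ on $\{V\le H\}$. For small $\epsilon'>0$, the function $V'=1+\epsilon'V$ satisfies
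$$\Lambda^L(2^{-1_B}V')\le\vartheta V'\quad\text{for some }\vartheta<1 .$$
On $\{V>H\}$ this follows from the bound on $\Lambda^LV$. On $\{V\le H\}$, the left side is at most $1-b/4+\epsilon'(H+C_3)$.

Iterating gives $\mathbb E\,2^{-\#\{1\le i\le n:\,x_{iL}\in B\}}\le C\vartheta^n$. Markov's inequality finishes the proof. ∎

## Appendix B. Counting inverse branches

*Proof of Lemma 2.2.* Choose $\epsilon_0$ so small that the components of the preimage under $f$ of any set of diameter $O(\epsilon_0)$ lie in small coordinate balls. Put $r_j=r(1+d^{-j/(8k)})$. Define $\mathcal G_j$ inductively as the set of branches $g$ on $B(o,r_j)$ such that
$$f\circ g\in\mathcal G_{j-1},\qquad r\|Dg\|\le\epsilon_0d^{-j/8}.$$
Given $j_0$, we can choose $r$ so small that every branch of length $j\le j_0$ at $o$ qualifies.

Let $j>j_0$ and $r'=(r_{j-1}+r_j)/2$. Let $\mathcal V$ be the hypersurface of critical values of $f$. By Lelong's monotonicity formula, the currents $f^{j-1}_*[\mathcal V]$ and $f^j_*\omega_{FS}$ have mass at most $Cr^{2k-2}d^{(k-1)j}$ in $B(o,2r)$.

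Suppose that $g\in\mathcal G_{j-1}$ and that $g(B(o,r'))$ meets $\mathcal V$. By Lelong's inequality, the hypersurface $g^{-1}(\mathcal V)$ has area at least $c(r_{j-1}-r')^{2k-2}$. The sum of these hypersurfaces is bounded by $f^{j-1}_*[\mathcal V]$. So there are at most $Cd^{(k-1)j+j/4}$ such branches.

Every other $g\in\mathcal G_{j-1}$ has $d^k$ lifts $\tilde g$ on $B(o,r')$, each with values in a small coordinate ball. Since $\sum\tilde g^*\omega_{FS}\le f^j_*\omega_{FS}$,
$$\sum_{\tilde g}\int_{B(o,r')}\|D\tilde g\|^2\le Cr^{2k-2}d^{(k-1)j}.$$
If $r\|D\tilde g\|>\epsilon_0d^{-j/8}$ somewhere in $B(o,r_j)$, the sub-mean value inequality shows that $\tilde g$ contributes at least $cr^{2k-2}d^{-j/2}$ to this sum. So there are at most $Cd^{(k-1)j+j/2}$ such lifts.

Thus $\pi_{j-1}-\pi_j\le Cd^{-j/2}$, with $C$ independent of $r$ and $j_0$. Taking $j_0$ large gives $\pi_j\ge1/2$. ∎
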